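\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\ib}{\int_{\partial}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}

\title[A critical nonlinear boundary condition]
{Mean convexity and the blow-up rate\\ for the linear heat equation\\
with a critical nonlinear boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
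Positive solutions of the heat equation in a bounded smooth domain
$\Omega\subset\R^n$ with the boundary condition $\partial u/\partial\nu=u^q$
are known to blow up at the self-similar (type I) rate if $q>1$ and $(n-2)q<n$.
We settle the critical case $q=n/(n-2)$, where the answer depends on the domain:
all positive solutions have type I blow-up if and only if $n=3$
or the mean curvature of $\partial\Omega$ is nonnegative.
No symmetry, monotonicity or energy bound is assumed.
\end{abstract}

\maketitle

\section{Introduction and main results}

Sharp estimates for superlinear parabolic problems are usually derived from a
Liouville theorem for a limiting problem in the whole space or the halfspace.
At the Sobolev exponent the limiting problem has positive steady states, called
bubbles, and one has to decide whether a solution can concentrate along them
in finite time. We decide this question for the problem
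\begin{equation}\label{P}
\left.\begin{aligned}
 u_t-\Delta u&=0&\qquad&\hbox{in }\Omega\times(0,T),\\
 u_\nu&=u^q&&\hbox{on }\partial\Omega\times(0,T).
\end{aligned}\quad\right\}
\end{equation}
Here $\Omega\subset\R^n$ is a bounded smooth domain with outer unit normal $\nu$,
and $q>1$. Every positive solution blows up at a finite time $T$.
The blow-up is of \emph{type I} if
\begin{equation}\label{typeI}
 u(x,t)\le C(T-t)^{-\beta},\qquad \beta:=\frac1{2(q-1)},
\end{equation}
for $x\in\overline\Omega$ and $t\in(T/2,T)$, and of \emph{type II} otherwise.

Set $q_S:=n/(n-2)$ if $n\ge3$ and $q_S:=\infty$ otherwise.
Estimate \eqref{typeI} was proved for all positive solutions by Hu \cite{Hu} if
$q\le1+1/n$, and by Quittner if $(n-2)q<n-1$ \cite{Q16} and finally if
$q<q_S$ \cite{Q}. The last result rests on a Liouville theorem which is false
for $q\ge q_S$. In the halfspace, type II solutions were constructed by Harada
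\cite{Ha} for some $q>q_S$, and by Wei, Ye, Zeng and Zhang \cite{WYZZ} for
$q=q_S$, $n=5$ and the nonlinearity $|u|^{q-1}u$, without a sign restriction.

More is known for the equation $u_t-\Delta u=u^{(n+2)/(n-2)}$. Type II blow-up
of positive solutions was excluded in radial classes in \cite{FHV,MM}, and
without symmetry by Wang and Wei \cite{WW} for $n\ge7$. One might therefore
expect \eqref{typeI} to persist at $q=q_S$. Our main result shows that this
depends on $\Omega$. Let $H$ be the mean of the principal curvatures of
$\partial\Omega$, with $H>0$ for a ball.

\begin{theorem}\label{thm1}
Let $n\ge3$ and $q=q_S$. All positive classical solutions of \eqref{P} have
type I blow-up if and only if $n=3$ or $H\ge0$ on $\partial\Omega$.
\end{theorem}

Thus the rate estimate of \cite{Q} extends to $q=q_S$ in every convex domain,
but fails in every annulus of dimension $n\ge4$. In particular, for $n\ge4$ the
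strict inequality $q<q_S$ in \cite[Theorem 2]{Q} cannot be relaxed.
By the maximum principle and the compactness of $\partial\Omega$,
Theorem~\ref{thm1} follows from two local statements.

\begin{theorem}\label{thm2}
Let $n\ge3$, $q=q_S$ and $x_0\in\partial\Omega$. If $n\ge4$, assume that $H\ge0$
near $x_0$. Then every positive classical solution of \eqref{P} with $T<\infty$
satisfies \eqref{typeI} for $x$ near $x_0$ and $t\in(T/2,T)$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $n\ge4$, $q=q_S$, $x_0\in\partial\Omega$, $H(x_0)<0$ and $r>0$.
Then \eqref{P} has a positive classical solution, with $T<\infty$, such that
$$\sup_{0<t<T}\|u(\cdot,t)\|_{H^1(\Omega)}<\infty,\qquad
 \lim_{t\to T}(T-t)^\beta\sup_{\Omega\cap B_r(x_0)}u(\cdot,t)=\infty.$$
\end{theorem}

The proof of Theorem~\ref{thm2} starts, as does that of \cite{WW}, with the energy
method of Giga and Kohn \cite{GK1,GK2}, which shows that a type II singularity
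contains a shrinking bubble. The new ingredient is a monotonicity formula attached
to a single bubble (Lemma~\ref{lem-mono}). It concerns a weighted integral of
$u^{1/2}$, in the spirit of Moser's estimates for small powers of supersolutions
\cite{Mo}. Other bubbles enter it with a favourable sign as long as they stay away
from the core of the given one. Hence no decomposition into several bubbles is
needed, and the formula holds for all $n\ge3$.

The idea of bounding modulation errors by the dissipation of energy goes back at
least to \cite{CMR}. The role of $H$ in the energy of a boundary bubble is classical
in elliptic theory, see \cite{AY}. A different kind of type II blow-up caused by the
geometry of the domain was found in \cite{PMW} for a supercritical Dirichlet problem.

\section{Notation and auxiliary results}\label{sec-aux}

From now on $n\ge3$, $q=q_S$ and $m:=(n-2)/2$, so that $q=1+1/m$ and $\beta=m/2$.
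Positive constants $C,c$ may change from line to line, and we pass to subsequences
without comment. The symbols $\int$ and $\ib$ denote integrals over the current
domain and over its boundary; balls are intersected with that domain.
We fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $[0,2]$ and
$\vartheta=0$ on $[3,\infty)$.

The \emph{rescaling} of $u$ about $(b,t_0)$, $b\in\partial\Omega$, with scale
$\ell\in(0,1]$ is $\ell^mu(b+\ell x,t_0+\ell^2t)$. It solves \eqref{P} in
$D:=\ell^{-1}(\Omega-b)$. If $\ell\to0$, then after a rotation $D$ converges smoothly
to $\R^n_+=\{x_1>0\}$. Local convergence of functions is understood up to the
boundary, after flattening it. The quantities $\iint u_t^2$ and
$$E(u):=\frac12\int|\nabla u|^2-\frac1{q+1}\ib u^{q+1}$$
are scaling invariant, and $\frac d{dt}E(u)=-\int u_t^2$.

Let $z\notin\overline D$, $\lambda:=\dist(z,D)$, and let $\ell\lambda$ be small.
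Then $z=\xi+\lambda\nu(\xi)$ with a unique $\xi\in\partial D$.
Derivatives $\partial_\lambda$ are taken with $\xi$ fixed. Set
$$\vr:=|x-z|,\qquad G:=\vr^{2-n},\qquad U=U_z:=((n-2)\lambda)^mG,$$
$$\zeta:=\frac\lambda m\,\partial_\lambda\log U
 =1+2\lambda\,\frac{\nu(\xi)\cdot(x-z)}{\vr^2}.$$
The functions $G$ and $G\zeta$ are harmonic in $D$, $U^{q-1}=(n-2)\lambda\vr^{-2}$,
and $|\zeta-1|\le2\lambda/\vr$. If the domain is $\R^n_+$, then the $U_z$ are the
\emph{bubbles}. Let $W$ be the bubble with $\xi=0$, $\lambda=1$, and
$S:=E(W)=(\frac12-\frac1{q+1})\ib W^{q+1}$. We use three known facts in $\R^n_+$.

\begin{itemize}
\item[(A)] Nonnegative weak $H^1_\loc$ solutions of $\Delta v=0$, $v_\nu=v^q$ are
classical, also if smooth linear lower order terms are added to the equation
\cite{Ch}. Without such terms, $v$ is zero or a bubble \cite{LZ}.
\item[(B)] The bounded solutions of $\Delta\eta=0$, $\eta_\nu=qW^{q-1}\eta$ are
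spanned by the components of $\nabla_zU_z$ at $U_z=W$ \cite{DPS}.
\item[(C)] $W$ is an extremal of the Sobolev trace inequality \cite{Es}. Hence
$\int|\nabla\eta|^2\ge q\ib W^{q-1}\eta^2$ if $\eta\in\dot H^1$ and $\ib W^q\eta=0$.
\end{itemize}
The divergence theorem, applied to an extension of $\nu$, gives
\begin{equation}\label{trace}
 \ib|F|\le C\int\bigl(|\nabla F|+|F|/\vr\bigr).
\end{equation}

\begin{lemma}\label{lem-geom}
Set $h:=U^{q-1}-U_\nu/U$ on $\partial D$. Then
\begin{equation}\label{hz}
 h=O(\ell),\qquad \zeta_\nu=(q-1)U^{q-1}\zeta+O(\ell).
\end{equation}
Let $\lambda$ be small, $0\le\chi\le1$, $\chi=1$ on $B_c(z)$ and $\chi=0$ outside $B_C(z)$.
Set $V_\lambda:=|\log\lambda|$ if $n\le4$ and $V_\lambda:=\lambda^{4-n}$ if $n\ge5$. Then
\begin{equation}\label{curv}
 \ib G^2\zeta h\chi=c_nH_D(\xi)\lambda^{3-n}+O(\ell V_\lambda),
\end{equation}
where $H_D$ is the mean curvature of $\partial D$, $c_3=0$, and $c_n>0$ for $n\ge4$.
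\end{lemma}

\begin{proof}
We have
$$h=(n-2)\vr^{-2}\bigl[(x-\xi)\cdot\nu(x)+\lambda(1-\nu(\xi)\cdot\nu(x))\bigr].$$
Since $|x-\xi|\le2\vr$ and $\ell\vr\le C$, this gives
$|h|+|\lambda\partial_\lambda h|\le C\ell$. Now \eqref{hz} follows from
$\zeta_\nu=\frac\lambda m\partial_\lambda(U^{q-1}-h)$, and so does \eqref{curv} for $n=3$.

Let $n\ge4$. Write $\partial D$ near $\xi$ as a graph over the tangent plane, with
coordinates $x'$ in the principal directions and principal curvatures $\kappa_i$.
With $\vr_0^2:=\lambda^2+|x'|^2$ we have $\vr=\vr_0(1+O(\ell\vr))$,
$\zeta=1-2\lambda^2\vr_0^{-2}+O(\ell\vr)$ and
$h=m\vr_0^{-2}\sum\kappa_ix_i^2+O(\ell^2\vr)$.
As $\ib G^2\vr\chi\le CV_\lambda$, we obtain \eqref{curv} with
$$c_n=m\int_{\R^{n-1}}\frac{|x|^2(|x|^2-1)}{(1+|x|^2)^n}\,dx
 =m\int_{\R^{n-1}}\frac{(|x|^2-1)^2}{(1+|x|^2)^n}\,dx .$$
The two integrals agree because their difference changes sign under $x\mapsto x/|x|^2$.
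\end{proof}

We select $z$ by the orthogonality condition
\begin{equation}\label{orth}
 \int(u-U_z)\,\vartheta(\vr/\lambda)\,\nabla_zU_z=0,
\end{equation}
and set $d(u,z):=\lambda^{-1}\|u-U_z\|_{L^2(B_{4\lambda}(z))}$.
The $z$-derivative of the left-hand side of \eqref{orth} is a uniformly negative
definite matrix up to $O(d(u,z))$. By the implicit function theorem, if $d(u,z_0)$ and
$\ell\lambda_0$ are small, then \eqref{orth} has a unique solution with
$|z-z_0|\le c\lambda_0$, and $|z-z_0|\le C\lambda_0d(u,z_0)$.
If $u$ depends on $t$, then $z$ is of class $C^1$ and
\begin{equation}\label{speed}
 |z'(t)|\le C\|u_t\|_{L^2(B_{3\lambda}(z))}.
\end{equation}
We write $\eta:=u-U_z$ and, for any function $g$, $[g]^2:=|\nabla g|^2+g^2/\vr^2$.

\begin{lemma}\label{lem-core}
Let $\theta\in\{0,1\}$, $\theta<n-2$ and $0<\kappa<1/4$. There exist
$R\ge1/\kappa$ and $C_\kappa,\delta>0$ with the following property.
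Let $u>0$ be smooth, $u_\nu=u^q$ on $\partial D$, let \eqref{orth} hold, and set
$B:=B_{R\lambda}(z)$. If $\ell\lambda+\|\eta\|_{L^{q+1}(\partial D\cap B)}\le\delta$, then
$$\int_B\frac\lambda\vr\,[\eta]^2\vr^{-\theta}\le\kappa\int_B[\eta]^2\vr^{-\theta}
 +C_\kappa\lambda^{2-\theta}\bigl(\|\Delta u\|_{L^2(B)}^2+\ell^2\bigr).$$
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$, $\xi=0$. Suppose that there are counterexamples with
$R=C_\kappa=1/\delta=k\to\infty$. Normalize $\hat\eta_k:=\eta_k/n_k$ by
$\int_B[\hat\eta_k]^2\vr^{-\theta}=1$. Then $\Delta\hat\eta_k\to0$ in $L^2_\loc$,
$\ell_k/n_k\to0$, and $\int_B[\hat\eta_k]^2\vr^{-1-\theta}>\kappa$.
The boundary condition reads $(\hat\eta_k)_\nu=p_k\hat\eta_k+hU/n_k$, where
$p_k:=(u_k^q-U^q)/\eta_k\to qW^{q-1}$ in $L^{n-1}_\loc$.

Thus $\hat\eta_k$ converges weakly in $H^1_\loc$ to a solution $\hat\eta$ of the
problem in (B). Testing with $\hat\eta_k$ times a cut-off function shows that the
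convergence is strong. Elliptic estimates on dyadic shells give
$|\hat\eta|\le C\vr^{(2+\theta-n)/2}$. Hence $\hat\eta=0$ by (B) and \eqref{orth},
and so $\int_B[\hat\eta_k]^2\vr^{-1-\theta}\to0$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}

After a time shift, $u$ is smooth on $\overline\Omega\times[0,T)$ and $u\ge c_0>0$.
Suppose, for contradiction, that
\begin{equation}\label{contra}
 (T-t_k)^\beta u(x_k,t_k)\to\infty\quad\hbox{for some }(x_k,t_k)\to(x_0,T).
\end{equation}
In Steps 1--4 we find bubbles near $x_0$ and follow them up to the time $T$.
Step 5 contains the monotonicity formula, and it is the only place where the
assumption on $H$ is used. Steps 6 and 7 give the contradiction for $n\ge5$ and
$n\le4$, respectively. Constants may depend on $u$.

\medskip
{\bf Step 1: Energy estimates.}
We first use the concavity argument of \cite{LP}. The function $Y:=\int u^2$ satisfies
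$$\tfrac12Y'=-2E+\tfrac{q-1}{q+1}\ib u^{q+1}=-(q+1)E+\tfrac{q-1}2\int|\nabla u|^2.$$
If $E\ge0$ on $[0,T)$, then $\iint u_t^2$ and $Y$ are bounded. Otherwise $F:=-E$ is
eventually positive, and $F'Y\ge(Y'/2)^2\ge\frac{q+1}2FY'$. Then $FY^{-(q+1)/2}$ is
nondecreasing, and integration of $Y'\ge2(q+1)F$ over $(t,T)$ gives
$T-t\le CY/F\le CY^{-(q-1)/2}$. In both cases
\begin{equation}\label{poly}
 \int u^2(\cdot,t)+\int_0^t\Bigl(\int(u_t^2+|\nabla u|^2)+\ib u^{q+1}\Bigr)\le C(T-t)^{-C}.
\end{equation}

Let $b\in\partial\Omega$. In Fermi coordinates centred at $b$, defined for $|x|<4r_0$,
the problem reads $ju_t=\dv(A\nabla u)$, $-u_{x_1}=u^q$. Here $j=1+O(|x|)$,
$A=I+O(|x|)$, $A_{11}=j$ and $A_{1i}=0$ for $i\ne1$.
Fix a large $s_0$. For $T'\in[T-\frac12e^{-s_0},T]$ and $s\ge s_0$ set
$$w(y,s):=e^{-\beta s}u(e^{-s/2}y,T'-e^{-s}),\qquad \omega:=e^{-|y|^2/4},\qquad
 \tilde\omega:=\omega\,\vartheta(e^{-s/2}|y|/r_0).$$
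Then $jw_s=\omega^{-1}\dv(\omega A\nabla w)-\beta jw+\mathbf b\cdot\nabla w$, where
$\mathbf b:=\frac12(A-j)y=O(e^{-s/2}|y|^2)$ and $\mathbf b_1=0$. Define
$$\cG:=\int(A\nabla w\cdot\nabla w+\beta jw^2)\tilde\omega,\qquad
 \cB:=\ib jw^{q+1}\tilde\omega,\qquad \cE=\cE_{b,T'}:=\frac{\cG}2-\frac{\cB}{q+1},$$
$$P:=\int jw_s^2\tilde\omega,\qquad X:=\int jww_s\tilde\omega,\qquad
 Y:=\int jw^2\tilde\omega,\qquad \iota:=e^{-s/4}.$$
Multiply the equation by $w_s\tilde\omega$ and by $w\tilde\omega$. On $\{|y|\le s\}$ the
errors have relative size $O(\iota)$. Elsewhere we use \eqref{poly} and
$\omega\le e^{-s^2/4}$. In the second identity the errors containing $w\nabla w$ are
integrated by parts, which produces no boundary terms. We get
\begin{equation}\label{GK}
\begin{gathered}
 \cE'\le-P+C\iota(P+\cG+\cB)+{\mathcal R},\\
 X=\cB-\cG+O(\iota(1+Y)),\qquad Y'=2X+O(\iota(1+Y)),
\end{gathered}
\end{equation}
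where ${\mathcal R}\ge0$ and $\int_s^\infty{\mathcal R}\le C\iota$.
With $p:=(q+3)/2\in(2,q+1)$ it follows that
\begin{equation}\label{X}
 X\ge-p\cE+c(\cG+\cB)-C\iota .
\end{equation}
Since $X^2\le YP\le C\cG P$, we deduce $\cG+\cB\le C_1\cE+C(P+\iota)$.
Inserting this in \eqref{GK} shows that, for suitable $C_2,C_3$, the function
$$\cF=\cF_{b,T'}:=e^{C_2\iota}\cE+C_3\iota+2\int_s^\infty{\mathcal R}
 \qquad\hbox{satisfies}\qquad \cF'\le-(1-C\iota)P.$$

We claim that $\cF\ge0$. Otherwise $F:=-\cF\ge c$ for large $s$. By \eqref{X},
$X\ge(p-o(1))F+cY$, hence $Y'=(2+o(1))X$ and
$F'\ge(1-o(1))X^2/Y\ge(p/2-o(1))FY'/Y$. This yields $Y'\ge cF\ge cY^{(p+2)/4}$,
which is impossible for all large $s$.

Since $\cF(s_0)\le C$ uniformly in $b$ and $T'$, we conclude that
\begin{equation}\label{GKb}
 |\cE-\cF|\le C\iota,\qquad \int_{s_0}^\infty P+\int_s^{s+1}(\cG+\cB)+Y(s)\le C.
\end{equation}
Let $t$ be close to $T$ and $0<r\le\sqrt{T-t}$. The choice $T'=t+r^2$ gives
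\begin{equation}\label{morrey}
 \int_{B_r(b)}u^2(\cdot,t)+\int_{t-r^2}^t\Bigl(\int_{B_r(b)}(r^2u_t^2+|\nabla u|^2)
 +\int_{\partial\Omega\cap B_r(b)}u^{q+1}\Bigr)\le Cr^2 .
\end{equation}
Interior estimates for the heat equation, and the maximum principle in the region
$\dist(x,\partial\Omega)>\frac12\sqrt{T-t}$, now imply
\begin{equation}\label{interior}
 u+r|\nabla u|+r^2|u_t|\le Cr^{-m},\qquad r:=\min\{\dist(x,\partial\Omega),\sqrt{T-t}\}.
\end{equation}
By covering, \eqref{morrey} extends to radii which are a fixed multiple of $r$.

\medskip
{\bf Step 2: The energy at $x_0$ is at least $S$.}

\begin{lemma}\label{lem-S}
Assume that the rescalings of $u$ about $(b_k,t_k)$, $t_k\to T$, with scales
$\ell_k\to0$ converge to a bubble, locally uniformly for $t<0$.
If $s_k\ge s_0$ and $e^{-s_k}/\ell_k^2\to\infty$, then $\liminf\cF_{b_k,t_k}(s_k)\ge S$.
\end{lemma}

\begin{proof}
By \eqref{GK} and \eqref{GKb}, $\cF=(\frac12-\frac1{q+1})\cB-\frac14Y'+O(\iota)$.
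Average this over the interval $[-2\log\ell_k-i,-2\log\ell_k]$. By Fatou's lemma the
lower limit of the averages is at least $S-o(1)$ as $i\to\infty$.
Since $\cF$ is nonincreasing, the assertion follows.
\end{proof}

The doubling lemma \cite[Lemma 5.1]{PQS}, applied to $u^{1/m}$ and the parabolic
distance, has the following consequence, in view of \eqref{interior} and parabolic
regularity.
\begin{itemize}
\item[(D)] If $t_k\to T$, $r_k\le\sqrt{T-t_k}$ and $r_k^mu(x_k,t_k)\to\infty$, then
suitable rescalings of $u$ converge locally uniformly to a bounded nontrivial
solution $v\ge0$ of \eqref{P} in $\R^n_+\times\R$. Their scales, and the parabolic
distances of their centres from $(x_k,t_k)$, are $o(r_k)$.
\end{itemize}
The same argument applies to limits of rescalings of $u$.

Apply (D) to \eqref{contra}. By \eqref{morrey} the limit satisfies
$\iint v_t^2<\infty$. We claim that $|t|^\beta\|v(\cdot,t)\|_\infty$ is unbounded as
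$t\to-\infty$. Suppose not. Then any limit of rescalings of $v$ about points $(b_k,0)$
with scales tending to infinity is independent of $t<0$ and bounded by
$C|t|^{-\beta}$, so it vanishes. Hence
$\bar v(t):=\sup_{\partial\R^n_+}v(\cdot,t)=o(|t|^{-\beta})$.
The variation of constants formula gives
$\bar v(t)\le C\int_{-\infty}^t(t-s)^{-1/2}\bar v(s)^q\,ds$. Since $\beta q=\beta+1/2$,
the number $\alpha:=\sup_{t<t_0}|t|^\beta\bar v(t)$ satisfies $\alpha\le C\alpha^q$.
So $\alpha=0$ if $-t_0$ is large, and $v\equiv0$, a contradiction.

We may therefore apply (D) to $v$ along times $t_k\to-\infty$, with
$r_k=|t_k|^{1/2}$. The new limit is independent of $t$, hence a bubble by (A).
By a diagonal argument it is a limit of rescalings of $u$ about points
$(b_k,t_k)\to(x_0,T)$. Lemma~\ref{lem-S} with constant $s_k=s$, and the continuity
of $\cE_{b,T'}(s)$ in $(b,T')$, give
\begin{equation}\label{density}
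 \lim_{s\to\infty}\cE_{x_0,T}(s)\ge S.
\end{equation}

\medskip
{\bf Step 3: Self-similar limits.}
The classification in the next lemma is not new; see \cite{CF}, and the account in
\cite{GOX} of the work of Sire, Wei, Wu and Ye. We include a short proof.

\begin{lemma}\label{lem-prof}
Let $w\ge0$ be a bounded nontrivial solution of
$\Delta w-\frac12y\cdot\nabla w=\beta w$ in $\R^n_+$, $w_\nu=w^q$.
Then $w=w(y_1)$, $0<w\le\beta^\beta$, and $\ib w^{q+1}\omega<\ib W^{q+1}$.
\end{lemma}

\begin{proof}
Parabolic estimates for $(-t)^{-\beta}w(x/\sqrt{-t})$ show that $\nabla w$ is bounded.
Expand the trace of $w$ as $\phi=\sum\phi_k$ in $L^2(\R^{n-1},\omega)$, where $\phi_k$ is
a Hermite polynomial of degree $k$. The corresponding component of $w$ is a bounded
solution of $\psi''-\frac12y_1\psi'=(\beta+\frac k2)\psi$, hence a multiple of
$\int_0^\infty\tau^{\beta+k/2-1}e^{-\tau-y_1\sqrt\tau}d\tau$. Therefore
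$$\phi^q=\sum\Lambda_k\phi_k,\qquad
 \Lambda_k:=\frac{\Gamma(\beta+\frac{k+1}2)}{\Gamma(\beta+\frac k2)},\qquad
 \frac{\Lambda_{k+2}}{\Lambda_k}=1+\frac1{m+k}.$$
Set $\alpha_k:=(k\Lambda_k)^{1/2}\|\phi_k\|$. Then
$\sum\alpha_k^2=2\langle\nabla\phi^q,\nabla\phi\rangle<\infty$.
The component of degree $k$ of $y\cdot\nabla\phi$ is $k\phi_k+2\Delta\phi_{k+2}$.
Integrating $\phi\,y\cdot\nabla\phi^q=q\phi^q\,y\cdot\nabla\phi$ against $\omega$, we obtain
$$\sum\alpha_k^2=-\sum\frac{k\Lambda_k}{m+k}\langle2\Delta\phi_{k+2},\phi_k\rangle.$$
We have $\|2\Delta\phi_{k+2}\|^2\le(k+2)(k+n-1)\|\phi_{k+2}\|^2$. Indeed, the usual
identification of Hermite and homogeneous polynomials turns $(2\Delta)^*(2\Delta)$
into $|x|^2\Delta$, and this is a bound for its eigenvalues. Hence
$$\sum\alpha_k^2\le\sum\Bigl(\frac{k(k+2m+1)}{(m+k)(m+k+1)}\Bigr)^{1/2}\alpha_k\alpha_{k+2}.$$
All the coefficients are less than $1$, so all $\alpha_k$ vanish and
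$\phi=\Lambda_0^m$.

The strict log-convexity of $\Gamma$ gives $\Lambda_0^2<\beta$. With $k:=n-1\ge2$ it
also gives $\Gamma(k)\le(k-1)^{k/2}\Gamma(k/2)$. Thus
$$\ib w^{q+1}\omega=(4\pi\Lambda_0^2)^{k/2}<(\pi(k-1))^{k/2}
 \le(k-1)^k\pi^{k/2}\frac{\Gamma(k/2)}{\Gamma(k)}=\ib W^{q+1}.$$
\end{proof}

\begin{lemma}\label{lem-tan}
Let $u_k$ be rescalings of $u$ about $(x_0,T)$ with scales $\ell_k\to0$.
A subsequence converges in $L^2_\loc$, for $t<0$, to
$u_\infty=(-t)^{-\beta}w_\infty(x/\sqrt{-t})$, where $w_\infty$ is zero or is as in
Lemma~\ref{lem-prof}. Moreover:
\begin{itemize}
\item[(i)] $\partial_tu_k\to\partial_tu_\infty$ strongly in
$L^2_\loc(\overline{\R^n_+}\times(-\infty,0))$;
\item[(ii)] $u_k\to u_\infty$ locally uniformly for $x\ne0$, $t<0$;
\item[(iii)] $\sup_{B_1\times[-2,-1]}u_k\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w_k$ be the corresponding time shifts of $w$. By \eqref{GKb},
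$\partial_sw_k\to0$ in $L^2_\loc$, and $w_k$ converges to a weak steady state $w_\infty$.
The convergence holds in $C_\loc(\R;L^2_\loc)$, weakly for the gradients, and in
$L^q_\loc$ for the traces. By (A), $w_\infty$ is classical.
Estimates \eqref{morrey} and \eqref{interior} bound the energy on all unit cylinders
uniformly, so the tails of the Gaussian integrals below are uniformly small.

These estimates also give
$\int_{B_1(b)}(|\nabla w_\infty|^2+|y\cdot\nabla w_\infty|^2)\le C$ for all
$b\in\partial\R^n_+$. If $w_\infty(y_i)\to\infty$, then $|y_i|\to\infty$ and $y_i/|y_i|$
tends to a tangential vector $e$. Apply (D) to $u_\infty$ at $(y_i,-1)$.
The limit $v$ satisfies $\nabla v(\cdot,t)\in L^2$ and $e\cdot\nabla v=0$.
So $\nabla v=0$, which contradicts the boundary condition. Thus $w_\infty$ is bounded.

(i) We use the Pohozaev identity of \cite{GK1}. Let
$\Xi w:=y\cdot\nabla w+\frac1{q+1}(n-1-\frac12|y|^2)w$. If the flat equation is
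multiplied by $\omega\,\Xi w$, then the boundary terms cancel and
$$\frac1{4(n-1)}\int|y|^2|\nabla w|^2\omega+\int\Pi(y)w^2\omega=-\int w_s\,\Xi w\,\omega,$$
with a quadratic polynomial $\Pi$. Do this for $w_k$ and $w_\infty$ with the extra
factor $\vartheta(|y|/r)$, and integrate over a bounded time interval. The cut-off
causes an error $O(e^{-r^2/8})$, and the coefficients $A,j$ cause an error $o(1)$ as
$k\to\infty$. Subtracting the two identities and letting $r\to\infty$, we see that
$|y|\nabla w_k$ converges strongly in $L^2_\loc$. Since $u_t$ corresponds to
$w_s+\frac12y\cdot\nabla w+\beta w$, (i) follows.

(ii) Suppose that $u_k$ is unbounded near $(x_*,t_*)$, $x_*\ne0$. By (D), (i) and (A),
a bubble arises there with scale $o(1)$. Apply Lemma~\ref{lem-S} with
$e^{-s}\in[r^2\ell_k^2,2r^2\ell_k^2]$, average, and use $\cE\le\cG/2$. Since $\nabla u_k$
converges strongly near $x_*$ to a bounded function, we get
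$S\le Cr^{n-2}+Ce^{-c/r^2}$ for all small $r$, which is false.
So $u_k$ is locally bounded for $x\ne0$, and (ii) follows.

(iii) Otherwise a subsequence converges in $C^1_\loc$ for $-2<t<-1$. Then the limit in
\eqref{density} equals $(\frac12-\frac1{q+1})\ib w_\infty^{q+1}\omega$, which is less
than $S$ by Lemma~\ref{lem-prof}.
\end{proof}

We shall often use the following consequence of (i). If $t_k\to T$, and the sets $O_k$
lie in $B_{C\sqrt{T-t_k}}(x_0)\times\{c\le\frac{T-t}{T-t_k}\le C\}$, then
\begin{equation}\label{small}
 |O_k|=o\bigl((T-t_k)^{(n+2)/2}\bigr)\quad\Longrightarrow\quad\iint_{O_k}u_t^2\to0 .
\end{equation}

\medskip
{\bf Step 4: Tracks of bubbles.}
Fix small constants $d_0,\kappa_0>0$. A pair $(z,t)$ is \emph{admissible} if
$u(\cdot,t)$ satisfies \eqref{orth}, $d(u(\cdot,t),z)\le d_0$ and
$|z-x_0|\le\kappa_0\sqrt{T-t}$.

\begin{lemma}\label{lem-adm}
Let $(z_k,t_k)$ be admissible and $t_k\to T$. Then $|z_k-x_0|=o(\sqrt{T-t_k})$, and the
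rescalings of $u$ about $(\xi_k,t_k)$ with scales $\lambda_k$ converge to $W$ in
$C_\loc(\R;L^2_\loc)$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem-tan} with $\ell_k=\sqrt{T-t_k}$, and suppose that
$|z_k-x_0|\ge c\ell_k$. Then
$\limsup\lambda_k^{-1}\|u(\cdot,t_k)\|_{L^2(B_{4\lambda_k}(z_k))}\le C(n)\kappa_0^m$.
This follows from (ii) if $\lambda_k=o(\ell_k)$, and from the convergence in $L^2_\loc$
at time $-1$ otherwise. It contradicts $d\le d_0$ if $d_0,\kappa_0$ are small.

By \eqref{morrey} and \eqref{small}, the rescalings with scales $\lambda_k$ converge in
$C_\loc(\R;L^2_\loc)$ to a weak steady state. It is $d_0$-close to $W$, so it is a bubble
with parameters close to those of $W$. Local uniqueness in \eqref{orth} shows that it is $W$.
\end{proof}

Consequently, there is $T_0<T$ such that both inequalities in the definition are strict
for all admissible pairs with $t\ge T_0$. On compact time intervals $u$ is bounded, so
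$\lambda$ is bounded below. By the implicit function theorem, every admissible pair
with $t\ge T_0$ lies on a $C^1$ curve of admissible pairs $(z(t),t)$, $T_0\le t<T$, which
satisfies \eqref{speed}. We call such a curve a \emph{track}.

If $|x_k-x_0|\le\sqrt{T-t_k}$ in (D), then $|x_k-x_0|=o(\sqrt{T-t_k})$ by
Lemma~\ref{lem-tan}(ii), and the limit is a bubble by \eqref{small}. So there are
admissible pairs $(z_k,t_k')$ with
\begin{equation}\label{create}
 |z_k-x_k|+|t_k'-t_k|^{1/2}=o(r_k).
\end{equation}
In particular, tracks exist by Lemma~\ref{lem-tan}(iii).

\medskip
{\bf Step 5: A monotonicity formula.}
Set $\gamma:=2-\frac32m$. Thus $\gamma=\frac54$ for $n=3$, $\gamma=\frac12$ for $n=4$, and
$\gamma<0$ for $n\ge5$. For functions of $r=|x|$ and $t$ let
$\cL:=\partial_t+\partial_r^2+\frac{3-n}r\partial_r$.
We fix $\chi(x,t)=\chi_0(|x|/\sqrt{-t})$, where $\chi_0$ is nonincreasing, equals $1$ near $0$,
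vanishes on $[L,\infty)$, and $\sqrt{\chi_0}\in C^2$. For $n\le4$ we also require
\begin{equation}\label{chi}
 \cL\chi\ge-\sigma\chi/|t|\qquad\hbox{for some }\sigma\in(0,\gamma/2).
\end{equation}

To construct $\chi_0$, start from $\chi_1(y):=e^{-y^2/4}(1-y^2/L^2)_+^6$. For $L\ge2$ a direct
computation gives \eqref{chi} with $\sigma=\frac{4-n}2+24L^{-2}$. Then put
$\chi_0:=\Psi(\chi_1)/\Psi(1)$, where $\Psi(0)=0$ and
$\Psi'(\tau)=\vartheta(-L^{-1}\log(1-\tau))$. The function $\Psi$ is concave, it is linear on
$[0,\frac12]$, and $|\Psi''(\chi_1)|(\chi_1')^2\le C/L$ because $(\chi_1')^2\le C(1-\chi_1)$.
So $\sigma$ increases by $O(1/L)$. Since $\frac{4-n}2<\frac\gamma2$, a large $L$ works.

Consider rescalings of $u$ about points $(b_k,t_k)\to(x_0,T)$, $t_k\le T$, with scales
$\ell_k\to0$. For each $k$ let a rescaled track be given on an interval
$I_k\subset[-1,-\frac1{16}]$. We omit the index $k$, write $u$ and $z(t)$ for the rescaled
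objects, and assume that
\begin{equation}\label{zsmall}
 \sup\nolimits_{I}|z|\to0 .
\end{equation}
All symbols $o(1)$ refer to $k\to\infty$ and are uniform in $t\in I$. Set
$$f:=(u/G)^{1/4},\qquad f_0:=(U/G)^{1/4}=((n-2)\lambda)^{m/4},\qquad g:=f-f_0,$$
$$J:=\int G^2f^2\chi,\qquad M:=\int_{B_L}G^2f^2,\qquad N:=\int G^2[g]^2\chi .$$
Given $R\ge4$ and $\delta\in(0,\frac12)$, we call an admissible pair \emph{simple} if
$|u/U_z-1|\le\delta$ on $B_{R\lambda}(z)$. Let $a(t)$ be the norm of $u_t(\cdot,t)$ in
$L^2(B_{R\lambda}(z))$ if $n\ge4$, and in $L^2(B_L)$ if $n=3$.

\begin{lemma}\label{lem-mono}
There exist $R$ and $\delta$ such that the following holds in the situation above.
If $(z(t),t)$ is simple for all $t\in I$, then there is $\cJ\in C^1(I)$ with
\begin{equation}\label{mono}
 \cJ'\ge cN+\int G^2f^2\cL\chi-C(a+a^2+o(1))M.
\end{equation}
If $n\le4$, then $\cJ=(1+o(1))J$ and $M\le C$.
If $n\ge5$, then $\cJ=-(c_*+o(1))\lambda^\gamma$ with $c_*=c_*(n)>0$, and $M\le C\lambda^\gamma$.
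\end{lemma}

\begin{proof}
\emph{Preliminary estimates.} Let $K:=\int G^2\frac\lambda\vr[g]^2\chi$. We call a term
\emph{negligible} if its modulus is at most
$$CK+o(1)(N+M)+CaM^{1/2}(N+M)^{1/2},$$
with $C$ independent of $R$ and $\delta$. The derivatives of $\chi$ are supported in a fixed
annulus on which $G\asymp1$. We have
\begin{equation}\label{Mlow}
 f_0^2\lambda^{4-n}\le CM,\qquad f_0^2\le C(N+M),\qquad \ell f_0^2V_\lambda=o(M).
\end{equation}
The first bound holds because $u\ge U/2$ on $B_{4\lambda}(z)$. The second follows by
integrating $f_0^2\le2f^2+2g^2$ over a fixed ball on which $\chi=1$. The third follows from
the first if $n\ge5$. If $n\le4$, then $f_0^2V_\lambda\to0$, while $u\ge c_0\ell^m$ gives
$M\ge c\ell^{1/2}$. By \eqref{trace} and $|\nabla\chi|^2\le C\chi$,
\begin{equation}\label{tr}
\begin{gathered}
 \ib G^2\frac{g^2}\vr\chi\le C(N+M),\qquad
 \ib G^2\frac{\lambda g^2}{\vr^2}\chi\le CK+o(1)(N+M),\\
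 \ib G^2f^2(\vr\chi+|\nabla\chi|)\le CM^{1/2}(N+M)^{1/2}.
\end{gathered}
\end{equation}
Next, $\dv(G^2\vr^{-2}(x-z))=-(n-2)G^2\vr^{-2}$. Multiply this by $g^2\chi$ and integrate by
parts. Since $(x-z)\cdot\nabla\chi\le C|z|$ and $|(x-z)\cdot\nu|\le\lambda+C\ell\vr^2$, we obtain
the Hardy inequality
\begin{equation}\label{hardy}
 N\le C\int G^2|\nabla f|^2\chi+\hbox{negligible terms}.
\end{equation}

The principal part of $\cJ$ is
$J_0:=\int G^2\zeta f^2\chi=\int G^{3/2}\zeta u^{1/2}\chi$. From $G\Delta u=\dv(G^2\nabla f^4)$
we find
\begin{equation}\label{J0}
 J_0'=4\int G^2\zeta|\nabla f|^2\chi+\int G^2\zeta f^2\chi_t+I_1+I_2,
\end{equation}
$$I_1:=\int\zeta\chi\dv(G^2\nabla f^2),\qquad I_2:=\int f^2\chi\,G^{1/2}\partial_t(G^{3/2}\zeta).$$
In the first two terms of \eqref{J0} we may replace $\zeta$ by $1$, with a negligible error.

\emph{The term $I_1$.} Green's formula gives
$$I_1=\int f^2\dv(G^2\nabla(\zeta\chi))+\ib G^2\bigl(\zeta\chi(f^2)_\nu-f^2(\zeta\chi)_\nu\bigr).$$
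Since $\dv(G^2\nabla\zeta)=0$ and $z\to0$, the first integral is
$\int G^2f^2(\cL\chi-\chi_t)+o(M)$. The term containing $\chi_\nu=O(\ell)|\nabla\chi|$ is
negligible by \eqref{tr}. So is
$f_0^2\ib G^2\chi\zeta_\nu=f_0^2\int G^2\nabla\chi\cdot\nabla\zeta=O(\lambda f_0^2)$.
We are left with $\ib G^2\chi(\zeta(f^2)_\nu-(f^2-f_0^2)\zeta_\nu)$.

Now $(f^2)_\nu=\frac12f^2(u^{q-1}-U^{q-1}+h)$. With $\tau:=f^2/f_0^2$ and \eqref{hz}, the
last integral becomes
\begin{equation}\label{bdry}
\begin{aligned}
 &\frac{f_0^2}2\ib G^2\chi\zeta U^{q-1}\bigl(\tau^{2q-1}-1-(2q-1)(\tau-1)\bigr)\\
 &\qquad+\frac{f_0^2}2\ib G^2\zeta h\chi+O(\ell)\ib G^2|f^2-f_0^2|\chi .
\end{aligned}
\end{equation}
The bracket in the first term is nonnegative by convexity, and $\zeta\ge0$ for
$\vr\ge2\lambda$. On $\{\vr<2\lambda\}$ the bracket is $O(g^2/f_0^2)$ because the pair is simple.
So the negative part of the first term is negligible by \eqref{tr}.
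The second term is at least $-o(M)$ by \eqref{curv}, \eqref{Mlow} and the assumption on $H$.
The third is negligible by \eqref{Mlow} and \eqref{tr}, since
$|f^2-f_0^2|\le Cg^2/\vr+f_0^2\vr$ on $B_L$. Using \eqref{hardy} we arrive at
\begin{equation}\label{J1}
 J_0'\ge cN+\int G^2f^2\cL\chi+I_2+\hbox{negligible terms}.
\end{equation}

\emph{The term $I_2$.} Write $z'=\lambda'\nu(\xi)+\mathbf v$ with $\mathbf v\perp\nu(\xi)$.
By \eqref{speed}, $|\lambda'|+|\mathbf v|\le Ca$, and the derivative of $\nu(\xi)$ is $O(\ell a)$. Hence
$$G^{1/2}\partial_t(G^{3/2}\zeta)=\lambda'\Phi-\mathbf v\cdot\nabla\Phi_1+O(\ell aG^2),$$
where $\Phi:=G^{1/2}\partial_\lambda(G^{3/2}\zeta)$ and
$\Phi_1:=G^2(\frac34+\frac{3m+2}{4m+2}(\zeta-1))$. The last summand contributes $O(aM)$ to
$I_2$. The second is negligible after an integration by parts, by \eqref{tr} and
$|\mathbf v\cdot\nu(x)|\le Ca\ell\vr$. Note that $|\Phi|+\vr|\nabla_z\Phi|\le CG^2/\vr$.
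We shall find a function $\cC(t)$ with
\begin{equation}\label{corr}
 \lambda'\int f^2\Phi\chi=\cC'+\hbox{negligible terms}.
\end{equation}

Let $n\ge4$. The integral of $f_0^2\Phi$ over the tangent halfspace at $\xi$ converges,
and equals $c_1\lambda^{\gamma-1}$ with $c_1=c_1(n)\in\R$. Set $\cC:=c_1\lambda^\gamma/\gamma$.
That integral differs from $f_0^2\int\Phi\chi$ by $O(f_0^2(1+\ell V_\lambda))=O(M)$.
So it suffices to show that
$$\int G^2\vr^{-1}|f^2-f_0^2|\chi\le C(MN)^{1/2}.$$
On $\{f\ge f_0/2\}$ this follows from $|f^2-f_0^2|\le3f|g|$. On the complement we have
$|f^2-f_0^2|\le f_0^2\le2f_0|g|\le4g^2$. If $n\ge5$, we conclude by
$f_0^2\int G^2\le CM$. If $n=4$, splitting at $\vr=r$ gives the bound $4rN+Cf_0^2/r$ for every
$r>0$, and $f_0^2\le CM$. This proves \eqref{corr}.

Let $n=3$. Take $\psi\in C_c^\infty((\frac14,4))$ with $\psi=1$ on $[\frac12,2]$, and set
$$\cC:=\tfrac45\lambda f_0^2\int\Phi\,\psi(u/U)\,\chi .$$
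We have $(\frac45\lambda f_0^2)'=\lambda'f_0^2$ and $|f^2-f_0^2\psi(u/U)|\le Cf|g|$. So the
derivative of the prefactor produces the left-hand side of \eqref{corr}, up to
$O(a(MN)^{1/2})$.

The derivatives of $\Phi$ and $\chi$ contribute $O((a+\lambda)f_0^2)$. For $0<r\le c$ we have
$f_0^2\le C(M/r+rN)$: integrate over $\{r<\vr<2r\}$ if $r\ge2\lambda$, and use \eqref{Mlow}
otherwise. Thus $f_0^2\le CM^{1/2}(N+M)^{1/2}$, and this contribution is negligible.

Finally, where $\psi'(u/U)\ne0$ we have $f\asymp f_0\asymp|g|$ and
$|\partial_t(u/U)|\le|u_t|/U+Ca/\lambda$. The derivative of $\psi(u/U)$ therefore
contributes at most
$$C\lambda^{1/2}f_0\int G\frac{|g|}\vr|u_t|\chi+Ca\int G^2f\frac{|g|}\vr\chi\le Ca(MN)^{1/2}.$$
This proves \eqref{corr} for $n=3$.

\emph{Proof of \eqref{mono}.} Set $\cJ:=J_0-\cC$. On $B_{R\lambda}(z)$ we have
$G^2[g]^2\asymp f_0^2\lambda^{2-n}[\eta]^2$, with constants depending only on $n$.
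Given $\kappa$, take $R$ from Lemma~\ref{lem-core} with $\theta=0$, and then $\delta$ so small
that this lemma applies. Since $\lambda/\vr\le\kappa$ outside $B_{R\lambda}(z)$, we get
$K\le C\kappa N+C_\kappa(a^2+\ell^2)M$. For small $\kappa$, \eqref{mono} now follows from
\eqref{J1}, \eqref{corr} and Young's inequality.

\emph{The size of $\cJ$ and $M$.} By \eqref{morrey},
$\int_{\{r<\vr<2r\}}G^2f^2\le Cr^\gamma$ for $\lambda\le r\le2L$. This gives the bounds on $M$.
By Lemma~\ref{lem-adm}, on any ball $B_{i\lambda}(z)$ with $i$ fixed we may replace $u$ by $U$
in $J$ and $J_0$, with an error $o(\lambda^\gamma)$.

If $n\le4$, then $W\notin L^2$, so $J/\lambda^\gamma\to\infty$. For each $i$ we have
$|\cJ-J|\le C\int G^2f^2\frac\lambda\vr\chi\le C_i\lambda^\gamma+CJ/i$. Hence $\cJ=(1+o(1))J$.

If $n\ge5$, then $\gamma<0$ and $\cJ=\cJ_*(\lambda)+o(\lambda^\gamma)$, where
$\cJ_*:=\int_{\R^n_+}G^{3/2}\zeta U^{1/2}-\cC$ is a multiple of $\lambda^\gamma$.
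By the definition of $\cC$,
$d\cJ_*/d\lambda=\frac m{2\lambda}f_0^2\int_{\R^n_+}G^2\zeta^2>0$. So the multiple is negative.
\end{proof}

From now on $R$ and $\delta$ are fixed. Lemma~\ref{lem-adm} and parabolic regularity imply:
\begin{itemize}
\item[(E)] If $(z_k,t_k)$ are admissible, $t_k\to T$, and $\lambda_k^mu\le C$ on
$B_{2R\lambda_k}(z_k)\times[t_k-\lambda_k^2,t_k]$, then $(z_k,t_k)$ is simple for large $k$.
\end{itemize}

\medskip
{\bf Step 6: The case $n\ge5$.} Set
$$\bar u(t):=\max\{u(x,s):\ T_0\le s\le t,\ |x-x_0|\le\sqrt{T-s}\}.$$
By Lemma~\ref{lem-tan}(iii), $(T-t)^{m/2}\bar u(t)\to\infty$. Hence there are $\tau_k\to0$ with
$$\bar u(T-\tau_k)\ge2^m\bar u(T-16\tau_k),$$
since otherwise $\bar u(T-\tau)=O(\tau^{-m/4})$. The value
$\bar u(T-\tau_k)=:\|W\|_\infty\mu_k^{-m}$ is attained at some $(x_k,t_k^1)$ with
$T-16\tau_k<t^1_k\le T-\tau_k$. We have $\mu_k=o(\sqrt{\tau_k})$, and
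$|x_k-x_0|=o(\sqrt{\tau_k})$ by Lemma~\ref{lem-tan}(ii).

Rescale with scale $\mu_k$ at time $t^1_k$ about the boundary point nearest to $x_k$.
By \eqref{interior} and \eqref{small}, the rescalings converge for $t\le0$ to a bubble with
maximum $\|W\|_\infty$. So there is a track with $\lambda(t_k^1)=(1+o(1))\mu_k$.
By Lemma~\ref{lem-adm}, $\bar u(t)\ge(1-o(1))\|W\|_\infty\lambda(t)^{-m}$ along it. Thus
$\lambda\ge(1-o(1))\mu_k$ on $[T-16\tau_k,t^1_k]$, and $\lambda(T-16\tau_k)\ge(2-o(1))\mu_k$.
Let $t_k^0$ be the last time before $t_k^1$ at which $\lambda=\frac32\mu_k$.
By (E), the track is simple on $[t^0_k,t^1_k]$.

Apply Lemma~\ref{lem-mono} on this interval, rescaling about $(x_0,T)$ with scale
$4\sqrt{\tau_k}$. We have $\int_Ia^2\to0$ by \eqref{small}, and
$\int G^2f^2\cL\chi=O(1)=o(\lambda^\gamma)$. Integration of \eqref{mono} gives
$-c_*\ge-c_*(3/2)^\gamma-o(1)$. This is false, since $\gamma<0$.

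\medskip
{\bf Step 7: The case $n\in\{3,4\}$.}
We first show that a simple bubble cannot persist on a positive background.

\begin{lemma}\label{lem-back}
Let $n\le4$ and $I=[-1,-\frac1{16}]$ in Lemma~\ref{lem-mono}. Then the rescalings cannot
converge in $L^2(B_L\times I)$ to a function which is continuous and positive up to the
boundary.
\end{lemma}

\begin{proof}
We have $|\cJ|+M\le C$, and $\int_Ia^2\le C$ by \eqref{morrey}. Hence $\int_IN\le C$ by
\eqref{mono}. If the limit is $v$, then $G^2\vr^{-2}g^2\to|x|^{-n-m}v^{1/2}$ almost
everywhere, because $z\to0$ and $f_0\to0$. This function is not integrable near $x=0$,
contrary to Fatou's lemma.
\end{proof}

Next we show that all admissible pairs with $t$ close to $T$ are simple.
Let $(z_k,t_k)$ be admissible but not simple, and $t_k\to T$. By (E) and \eqref{create},
there are tracks $\hat z_k$ and times $\hat t_k$ with
$$|\hat t_k-t_k|\le2\lambda_k^2,\qquad|\hat z_k(\hat t_k)-z_k|\le3R\lambda_k,\qquad
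 \hat\lambda_k(\hat t_k)=o(\lambda_k).$$
By \eqref{speed} and \eqref{small}, $\hat z_k$ moves by $o(\lambda_k)$ on
$[\hat t_k-\lambda_k^2,\hat t_k]$. Rescale about $(\hat\xi_k(\hat t_k),\hat t_k)$ with scale
$\lambda_k$. Then $\hat z_k$ satisfies \eqref{zsmall}, and the rescalings converge to a bubble
by Lemma~\ref{lem-adm}. By Lemma~\ref{lem-back}, for large $k$ the track $\hat z_k$ is not
simple at some time of that interval.

Thus every non-simple pair $(z,t)$ with $t$ close to $T$ gives rise to a non-simple pair
$(\hat z,\hat t)$ with $\hat\lambda\le\lambda/2$ and $|\hat t-t|\le3\lambda^2$.
Since $\lambda^2=o(T-t)$, this can be repeated indefinitely. We obtain admissible pairs
in a compact time interval whose scales tend to zero, which is impossible.

Now fix a track. It is simple near $T$. By Lemma~\ref{lem-back}, every limit $u_\infty$ in
Lemma~\ref{lem-tan} is zero. In the original variables set
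$$J(t):=\int_\Omega G^{3/2}u^{1/2}\chi(x-x_0,t-T)\,dx.$$
Then $0<J(t)\le C(T-t)^{\gamma/2}$ by \eqref{morrey}. Fix $\sigma'\in(\sigma,\gamma/2)$.
Since $J(t)(T-t)^{-\sigma'}\to0$, there are $t_k\to T$ at which this function attains its
maximum over $[t_k,T)$. Rescale about $(x_0,T)$ with scale $\sqrt{T-t_k}$. Then
\begin{equation}\label{decay}
 J(t)\le|t|^{\sigma'}J(-1)\qquad\hbox{for }-1\le t<0 .
\end{equation}

Let $t\in I:=[-1,-\frac12]$. Since $u_\nu\ge0$, the Gaussian lower bound for the Neumann heat
kernel gives $\int_{B_L}u(\cdot,t)\le C\inf_{B_L}u(\cdot,-\frac14)$. Therefore
$$M(t)\le J(t)+C\Bigl(\int_{B_L}u(\cdot,t)\Bigr)^{1/2}\le J(t)+CJ(-\tfrac14)\le CJ(-1).$$
By \eqref{mono}, \eqref{chi} and $\cJ=(1+o(1))J$,
$$(|t|^{-\sigma}\cJ)'\ge-C(a+a^2+o(1))J(-1)\qquad\hbox{on }I.$$
As $u_\infty=0$, Lemma~\ref{lem-tan}(i) gives $\int_Ia^2\to0$. Hence
$J(-\frac12)\ge(2^{-\sigma}-o(1))J(-1)$, which contradicts \eqref{decay}.
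Theorem~\ref{thm2} is proved.\qed

\section{Proof of Theorem~\ref{thm3}}

We work in $D=\Omega$ with $z$ close to $x_0$, and write
$\|\cdot\|:=\|\cdot\|_{H^1(\Omega)}$ and $a(t):=\|u_t(\cdot,t)\|_{L^2(\Omega)}$.
Hardy's inequality gives $\int[\eta]^2\le C\|\eta\|^2$.
Constants are independent of the small parameter $\eps$ introduced below.

\medskip
{\bf Step 1: The energy near a bubble.} Since $n\ge4$, direct integration gives
\begin{equation}\label{Unorm}
 \|U\|_{L^2(\Omega)}+\|U\|_{L^{(q+1)/q}(\partial\Omega)}\le C\lambda^{3/4},\qquad
 \ib U^2\le C\lambda,\qquad\ib U^2\vr^2\le C\lambda^2 .
\end{equation}
By \eqref{curv} with $\chi=1$ and $H(x_0)<0$,
\begin{equation}\label{neg}
 \ib U^2\zeta h\le-c\lambda .
\end{equation}
Hence $\partial_\lambda E(U_z)=-\frac m\lambda\ib U^2\zeta h>0$. As $E(U_z)\to S$ for
$\lambda\to0$, we have $E(U_z)\ge S$. Taylor expansion now yields, for small $\|\eta\|$,
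\begin{equation}\label{taylor}
 E(U+\eta)\ge S+\tfrac12Q(\eta)-C\lambda^{3/4}\|\eta\|-o(\|\eta\|^2),
\end{equation}
where $Q(\eta):=\int|\nabla\eta|^2-q\ib U^{q-1}\eta^2$. Similarly, the functional
$F(u):=\int|\nabla u|^2-\ib u^{q+1}$ satisfies
\begin{equation}\label{nehari}
 F(U+\eta)=-(q-1)\ib U^q\eta+O(\lambda^{3/4}+\|\eta\|^2).
\end{equation}

Let $z_0:=x_0+\lambda_0\nu(x_0)$ and $\alpha_\pm:=1\pm C_0\sqrt\eps$. As $\lambda_0\to0$,
$$E(\alpha U_{z_0})\to\Bigl(\frac{\alpha^2}2-\frac{\alpha^{q+1}}{q+1}\Bigr)\ib W^{q+1},\qquad
 F(\alpha U_{z_0})\to(\alpha^2-\alpha^{q+1})\ib W^{q+1}.$$
We can thus fix $C_0=C_0(n)$ and, for each small $\eps$, choose $\lambda_0\le\eps^2$ so that
\begin{equation}\label{data}
\begin{gathered}
 E(\alpha U_{z_0})\le S+\eps\quad\hbox{for }\alpha_-\le\alpha\le\alpha_+,\\
 E(\alpha_\pm U_{z_0})<S-\eps,\qquad\pm F(\alpha_\pm U_{z_0})<0 .
\end{gathered}
\end{equation}
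Let $u=u_\alpha$ be the solution of \eqref{P} with initial datum $\alpha U_{z_0}$, and let
$T_\alpha$ be its maximal existence time. By the standard local theory, $u$ is positive,
smooth for $t>0$, and continuous in $(\alpha,t)$ with values in $H^1\cap C(\overline\Omega)$.
Its energy is strictly decreasing, since $\int u_t=\ib u^q>0$. Put
$$I_\alpha:=\{0\}\cup\{0<t<\min(T_\alpha,\sqrt\eps):\ E(u(\cdot,t))\ge S-\eps\}.$$
This is an interval, and $\int_{I_\alpha}a^2\le2\eps$.

\medskip
{\bf Step 2: The solution stays near a bubble.}
We claim that there is a continuous solution $z(t)$ of \eqref{orth} on $I_\alpha$ with
\begin{equation}\label{trap}
 |z-x_0|\le C\eps^{3/4},\qquad\|\eta\|_{L^2(\Omega)}=o(\sqrt\eps),\qquad\|\eta\|\le C\sqrt\eps .
\end{equation}
At $t=0$ we have $\lambda\asymp\lambda_0$ and $\|\eta\|\le C\sqrt\eps$. While $\|\eta\|$ is small,
$\lambda$ is bounded below on compact time intervals. So it suffices to prove \eqref{trap} as
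long as $\|\eta\|\le\eps^{1/4}$. The first two bounds follow from
$\int_{I_\alpha}a\le C\eps^{3/4}$, \eqref{speed} and \eqref{Unorm}.

Set $Y:=\lambda^{-2}\int\eta^2\vartheta(\vr/(R_0\lambda))$, so that $Y\le C\|\eta\|^2$.
If the constant $R_0$ is large, then \eqref{trace} gives
$q\ib U^{q-1}\eta^2\le\frac12\|\eta\|^2+CY$. Hence \eqref{taylor} and $E\le S+\eps$ imply
$\|\eta\|^2\le C(\eps+Y)$. Lemma~\ref{lem-core} with $\theta=0$ gives
$Y\le C\kappa\|\eta\|^2+C_\kappa\lambda^2(a^2+1)$. Fixing $\kappa$ small, we obtain
$\|\eta\|^2\le C(\eps+\lambda^2a^2)$.

Thus $\|\eta\|\le C\lambda a$ whenever $Y\ge C_1\eps$, with $C_1$ large. At such times
\eqref{speed} gives $Y'\le Ca\|\eta\|/\lambda\le Ca^2$. Hence $Y\le C\eps$ throughout, and
\eqref{trap} follows.

\medskip
{\bf Step 3: The choice of $\alpha$.}
Suppose that for every $\alpha\in[\alpha_-,\alpha_+]$ the energy falls below $S-\eps$ before
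the time $\min(T_\alpha,\sqrt\eps)$. Then $t_\alpha:=\max I_\alpha$ is continuous in $\alpha$,
because the energy is strictly decreasing, and $t_{\alpha_\pm}=0$. By \eqref{data} there is
$\alpha$ such that $F(u)=0$ and $E(u)\le S-\eps$ at the time $t_\alpha$.

At that time $\ib U^q\eta=o(\sqrt\eps)$ by \eqref{nehari} and \eqref{trap}. If this happens
for a sequence $\eps\to0$, then the rescalings of $\eta/\sqrt\eps$ about $\xi$ with scale
$\lambda$ converge weakly to a function to which (C) applies. The boundary term of $Q$
converges and the gradient term is lower semicontinuous, so $Q(\eta)\ge-o(\eps)$.
Now \eqref{taylor} gives $E(u)\ge S-o(\eps)$, a contradiction.

Hence for small $\eps$ we can fix $\alpha$ with $I_\alpha=[0,\min(T,\sqrt\eps))$, where
$T:=T_\alpha$.

\medskip
{\bf Step 4: The curvature forces collapse.}
Set $\cW:=\int[\eta]^2/\vr$. By \eqref{trace} and the Sobolev trace inequality,
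$$\ib\eta^2\vr^{-2}+\|\eta\vr^{-1/2}\|^2_{L^{q+1}(\partial\Omega)}\le C\cW.$$
Multiply $\Delta\eta=u_t$ by $\eta/\vr$. Since $\Delta\vr^{-1}=(3-n)\vr^{-3}$,
$$\int\frac{|\nabla\eta|^2}\vr+\frac{n-3}2\int\frac{\eta^2}{\vr^3}
 =-\int\frac{u_t\eta}\vr+\ib\frac{\eta\eta_\nu}\vr-\frac12\ib\eta^2(\vr^{-1})_\nu .$$
Here $|\eta_\nu|\le C(U+\lambda\vr^{-2}|\eta|+|\eta|^q)$ and
$|(\vr^{-1})_\nu|\le\lambda\vr^{-3}+C\vr^{-1}$. Using $n\ge4$, \eqref{trace} and \eqref{Unorm}, we get
$$c\cW\le a\|\eta\|+\|\eta\|^2+(\lambda\cW)^{1/2}+\|\eta\|^{q-1}\cW+\int\lambda\vr^{-2}[\eta]^2 .$$
By Lemma~\ref{lem-core} with $\theta=1$, the last term is at most
$\kappa\cW+C_\kappa\lambda(a^2+1)$. In view of \eqref{trap},
\begin{equation}\label{Wsmall}
 \cW\le C\sqrt\eps\,(1+a^2)\qquad\hbox{on }I_\alpha\setminus\{0\}.
\end{equation}

The function $Z:=U\zeta$ is harmonic, so $\ib UZ_\nu=\ib ZU_\nu$. By \eqref{hz},
$Z_\nu=qU^{q-1}Z+O(U)$. Therefore
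$$\int u_tZ=\ib(u^qZ-uZ_\nu)
 =\ib U^2\zeta h+\ib(u^q-U^q-qU^{q-1}\eta)Z+O\Bigl(\ib U|\eta|\Bigr).$$
Since $q\le2$, the second integrand on the right is $O(U^{q-1}\eta^2)$, and its integral is
$O(\lambda\cW)$. The last term is $O(\lambda\cW^{1/2})$ by \eqref{Unorm}. For small $\eps$,
\eqref{neg} and \eqref{Wsmall} yield
\begin{equation}\label{drift}
 \lambda^{-1}\int u_tZ\le-c+a^2 .
\end{equation}

If $n\ge5$, then $\|Z\|_{L^2(\Omega)}\le C\lambda$. So \eqref{drift} gives $a\ge c$, and hence
$|I_\alpha|\le C\eps$.

If $n=4$, then $\lambda^{-1}Z=2G\zeta$. We have $|\partial_t(G\zeta)|\le Ca\vr^{-3}$ and
$\int u\vr^{-3}\le C(1+\cW^{1/2})\le C(1+a)$. Thus $X:=\int uG\zeta$ satisfies
$X'\le-c+Ca^2$. Moreover $X(0)\le C\lambda_0|\log\lambda_0|\le C\eps$. Since $u>0$, and $\zeta\ge0$
for $\vr\ge2\lambda$, we also have $X\ge-C\lambda\ge-C\eps^{3/4}$. Hence
$|I_\alpha|\le C\eps^{3/4}$.

In both cases $|I_\alpha|<\sqrt\eps$. So $T<\sqrt\eps$, and \eqref{trap} holds on $[0,T)$.
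In particular, $u$ is bounded in $H^1(\Omega)$.

\medskip
{\bf Step 5: The blow-up is of type II.}
Since $z'\in L^2(0,T)$, the limit $\lambda(T)$ exists. Suppose that it is positive. Then $U$ is
bounded. Choose points $(x_k,t_k)$ at which $u$ attains its maximum $M_k\to\infty$ over
$\overline\Omega\times[0,t_k]$. By parabolic regularity, $u(\cdot,t_k)\ge M_k/2$ on the ball of
radius $cM_k^{-1/m}$ about $x_k$. Hence $\|\eta(\cdot,t_k)\|_{L^{2n/(n-2)}(\Omega)}\ge c$ for
large $k$, which contradicts \eqref{trap} for small $\eps$.

So $\lambda(T)=0$, and $\lambda(t)\le C\int_t^Ta=o(\sqrt{T-t})$. By \eqref{trap},
$B_{4\lambda}(z)\subset B_r(x_0)$ and $\sup_{B_{4\lambda}(z)}u(\cdot,t)\ge c\lambda^{-m}$.
As $\beta=m/2$, Theorem~\ref{thm3} follows.\qed

\begin{remark}\rm
For $n\ge5$, inserting $u\approx U_z$ in the identity for $\int u_tZ$ suggests the law
$\lambda'\approx c(n)H(\xi)$. It would give $\|u(\cdot,t)\|_\infty\asymp(T-t)^{-2\beta}$ in
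Theorem~\ref{thm3}. We have not proved this rate. We also make no claim for $q>q_S$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AY} Adimurthi and S.L. Yadava,
\emph{Positive solution for Neumann problem with critical non linearity on boundary},
Comm. Partial Differential Equations 16 (1991), 1733--1760.

\bibitem{Ch} P. Cherrier,
\emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes},
J. Funct. Anal. 57 (1984), 154--206.

\bibitem{CF} M. Chleb\'\i k and M. Fila,
\emph{Some recent results on blow-up on the boundary for the heat equation},
Banach Center Publ. 52 (2000), 61--71.

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el,
\emph{Dynamics near the ground state for the energy critical nonlinear heat equation in
large dimensions}, Comm. Math. Phys. 352 (2017), 215--285.

\bibitem{DPS} J. D\'avila, M. del Pino and Y. Sire,
\emph{Nondegeneracy of the bubble in the critical case for nonlocal equations},
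Proc. Amer. Math. Soc. 141 (2013), 3865--3870.

\bibitem{PMW} M. del Pino, M. Musso and J. Wei,
\emph{Geometry driven type II higher dimensional blow-up for the critical heat equation},
arXiv:1710.11461.

\bibitem{Es} J.F. Escobar, \emph{Sharp constant in a Sobolev trace inequality},
Indiana Univ. Math. J. 37 (1988), 687--698.

\bibitem{FHV} S. Filippas, M.A. Herrero and J.J.L. Vel\'azquez,
\emph{Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation
with critical nonlinearity}, Proc. Roy. Soc. London A 456 (2000), 2957--2982.

\bibitem{GK1} Y. Giga and R.V. Kohn,
\emph{Asymptotically self-similar blow-up of semilinear heat equations},
Comm. Pure Appl. Math. 38 (1985), 297--319.

\bibitem{GK2} Y. Giga and R.V. Kohn,
\emph{Characterizing blowup using similarity variables},
Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem{GOX} Y. Guo, Y. Ouyang and J. Xie,
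\emph{An optimal Liouville theorem for the fully fractional heat equation}, arXiv:2611.26767.

\bibitem{Ha} J. Harada,
\emph{Non self-similar blow-up solutions to the heat equation with nonlinear boundary
conditions}, arXiv:1303.5521.

\bibitem{Hu} B. Hu,
\emph{Remarks on the blowup estimate for solution of the heat equation with a nonlinear
boundary condition}, Differential Integral Equations 9 (1996), 891--901.

\bibitem{LP} H.A. Levine and L.E. Payne,
\emph{Nonexistence theorems for the heat equation with nonlinear boundary conditions and for
the porous medium equation backward in time}, J. Differential Equations 16 (1974), 319--334.

\bibitem{LZ} Y.Y. Li and M. Zhu,
\emph{Uniqueness theorems through the method of moving spheres},
Duke Math. J. 80 (1995), 383--417.

\bibitem{MM} H. Matano and F. Merle,
\emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation},
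Comm. Pure Appl. Math. 57 (2004), 1494--1541.

\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations},
Comm. Pure Appl. Math. 17 (1964), 101--134.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet,
\emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I},
Duke Math. J. 139 (2007), 555--579.

\bibitem{Q16} P. Quittner,
\emph{Liouville theorems for scaling invariant superlinear parabolic problems with gradient
structure}, Math. Ann. 364 (2016), 269--292.

\bibitem{Q} P. Quittner,
\emph{An optimal Liouville theorem for the linear heat equation with a nonlinear boundary
condition}, arXiv:2009.13923.

\bibitem{WW} K. Wang and J. Wei,
\emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical
nonlinear heat equation}, arXiv:2101.07186.

\bibitem{WYZZ} J. Wei, Z. Ye, X. Zeng and Q. Zhang,
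\emph{Co-existence of Type II blow-ups with multiple blow-up rates for five-dimensional heat
equation with critical nonlinear boundary conditions}, arXiv:2404.11134.

\end{thebibliography}

\end{document}
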